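\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Pre}{\mathrm{Pre}}
\newcommand{\Post}{\mathrm{Post}}
\newcommand{\poly}{\mathrm{poly}}

\title{Fooling Read-Once Linear Branching Programs in Gaussian Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
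Read-once branching programs can be fooled with polylogarithmic seed length even when they choose the order in which to read their input. The known generators depend on the program reading \emph{coordinates}. For read-once programs that query linear forms, and so choose their own basis, no generator with polylogarithmic seed has been known, either over $\F_2$ or over the reals.

We give such a generator for Gaussian and spherical inputs. It has seed length $O(\log^3(nS/\eps))$, and it $\eps$-fools every size-$S$ branching program on $\R^n$ whose linear threshold queries are orthogonal along each path. The directions may be chosen adaptively and are unknown to the generator. The problem over $\F_2$ remains open.

The generator is a weighted sum of boundedly independent Gaussian vectors, as proposed by Kane for polynomial threshold functions. The analysis also covers non-orthogonal queries, at a cost nearly linear in the condition number of their Gram matrix. In particular, a polylogarithmic seed fools the XOR, or any other symmetric function, of a well-conditioned family of halfspaces. This settles the well-conditioned Gaussian case of a question of Qin, Yao, Zhao and Zhou.
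\end{abstract}

\section{Introduction}

A basic task in derandomization is to replace a high-dimensional random input by one drawn from a small explicit set. When the input is a standard Gaussian vector $g\in\R^n$, we ask for a \emph{pseudorandom generator} (PRG) $G:\bits^\ell\to\R^n$ such that every test $f$ in a given class satisfies
\[
 \Big|\,\underset{y\in\bits^\ell}{\E} f(G(y))-\E f(g)\Big|\le\eps .
\]
We then say that $G$ \emph{$\eps$-fools} the class with seed length $\ell$. Averaging over the $2^\ell$ seeds estimates $\E f(g)$ deterministically, with only black-box access to $f$.

Among the most studied tests are those that make one pass over the input with little memory, namely read-once branching programs. For polynomial-size programs that read $n$ bits in a known order, Nisan~\cite{Nis92} obtained seed length $O(\log^2n)$ (see also~\cite{INW94}). A line of work including~\cite{BPW11,IMZ12,RSV13,HLV17} then sought generators that do not need to know the order. Forbes and Kelley~\cite{FK18} achieved this with seed length $O(\log^3n)$. Chen, Lyu, Tal and Wu~\cite{CLTW23} obtained the same bound for programs that choose the next coordinate adaptively.

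The next freedom one can give the program is the choice of \emph{basis}. Gryaznov, Pudl\'ak and Talebanfard~\cite{GPT22} introduced read-once \emph{linear} branching programs, which query linearly independent forms over $\F_2$. Strong average-case lower bounds are known for the main variants of this model~\cite{GPT22,CL23,LZ26}, but generators with polylogarithmic seed are not. The generators for unknown order do not adapt in any obvious way. They fix the input a few coordinates at a time, and once some coordinates are fixed, independent linear forms can become dependent. The restricted program is then no longer read-once.

The same question arises for Gaussian inputs, where it is especially natural: the distribution has no preferred coordinates, and its coordinates in \emph{every} orthonormal basis are independent. Rotation-invariant classes have accordingly been the focus of Gaussian pseudorandomness. Short seeds are known for halfspaces~\cite{KM15}, polynomial threshold functions~\cite{Kan11,Kan14,Kan15,OST20,KM22} and polytopes~\cite{HKM12,CDS19}. A small-space computation on $n$ linear measurements need not belong to any of these classes. It can be viewed as a function of halfspaces, but the generators for general or monotone functions of $m$ halfspaces have seed length at least linear in $m$~\cite{GOWZ10,CDS19}. Over the Boolean cube, Qin, Yao, Zhao and Zhou~\cite{QYZZ26} recently fooled $t$-out-of-$m$ thresholds of halfspaces with seed length polynomial in $t$, $\log m$, $\log n$ and $1/\eps$. They ask whether polylogarithmic dependence on $m$ is possible for majorities, XORs and other symmetric functions of halfspaces.

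\section{Our Work}

We construct a generator for read-once linear branching programs in Gaussian space. Each vertex of such a program measures $\ip{u}{x}$ for some unit vector $u$ and branches on the interval containing the answer. The program is \emph{orthogonal} if the vectors along each path are pairwise orthogonal, which is the read-once condition in this setting. Its \emph{size} is its number of edges. Formal definitions appear in Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:main}
For all $n,S$ and $0<\eps<1/2$, there is an explicit PRG with seed length $O(\log^3(nS/\eps))$ that $\eps$-fools orthogonal programs of size $S$ on $\R^n$.
\end{theorem}

We know of no earlier generator with seed length $o(n)$ for this class, even for constant-width programs that read a single unknown basis. Programs that query the signs of coordinates are a special case. So for polynomial size and error, Theorem~\ref{thm:main} matches the $O(\log^3n)$ bound of~\cite{FK18,CLTW23} while allowing every basis.

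The theorem transfers to the sphere.

\begin{corollary}\label{cor:sphere}
For $n\ge3$, there is an explicit PRG with seed length $O(\log^3(nS/\eps))$ that $\eps$-fools orthogonal programs of size $S$ with respect to the uniform measure on the unit sphere of $\R^n$.
\end{corollary}

It also applies to thresholds of additive functions in an unknown basis, with no bound on the weights. Examples are $\ell_p$ balls and Orlicz balls with any center and orientation.

\begin{corollary}\label{cor:additive}
There is an explicit PRG with seed length $O(\log^3(nB/\eps))$ that $\eps$-fools every test
\[
 \one\Big[\sum_{i=1}^n\psi_i(\ip{u_i}{x})\le\theta\Big],
\]
where $u_1,\dots,u_n$ is an orthonormal basis and each $\psi_i:\R\to\R$ is piecewise monotone with at most $B$ pieces.
\end{corollary}

\subsection{Our Techniques}

We use a generator of Kane~\cite{Kan14}. Call a random vector a \emph{$d$-design} if its moments up to degree $d$ are those of a standard Gaussian. Kane writes a Gaussian as a small multiple of a design plus Gaussian noise, and then treats the noise in the same way. Each round shrinks the remaining noise by a constant factor, so after logarithmically many rounds it can be discarded. This construction suits our problem for two reasons. Designs and Gaussian noise look the same in every basis. Also, fixing the earlier rounds only shifts and rescales the input, and this preserves orthogonality of the queries.

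It remains to show that one round, a design plus noise, fools an orthogonal program. This is a Gaussian form of the ``bounded independence plus noise'' statements of Haramaty, Lee and Viola~\cite{HLV17}. We follow Forbes and Kelley~\cite{FK18} in sorting the high-degree terms of the program by the step at which their degree reaches $k$, and in bounding each group by a second moment. As in~\cite{CLTW23}, the groups are indexed by the parts of the graph, which accommodates adaptivity. We grade by Hermite degree, so the decomposition does not refer to any basis.

The Gaussian setting brings a difficulty that is absent on the cube. A Boolean query raises the degree by at most one, so the degree reaches $k$ exactly, and a design controls the resulting polynomial. A Gaussian query is discontinuous and contributes infinitely many degrees at once. The group that crosses $k$ is therefore not a polynomial, and designs may have heavy tails. We show that, after noise, the square of the Hermite tail of one query is bounded \emph{at every point} by a low-degree polynomial with exponentially small mean (Lemma~\ref{lem:tail}). The bound is independent of the dimension and of the query.

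\subsection{The Non-Orthogonal Case}

For $\kappa\ge1$, a \emph{$\kappa$-conditioned program} of size $S$ is a function $f(x)=F(Ax)$, where $F$ is an orthogonal program of size $S$ on $\R^m$ and $A\in\R^{m\times n}$ satisfies $I\preceq AA^\top\preceq\kappa I$. After rescaling, this includes every small-space computation that reads the forms $\ip{a_1}{x},\dots,\ip{a_m}{x}$ once each, in any adaptive order, provided their Gram matrix has condition number at most $\kappa$. The answers are now correlated under the true Gaussian distribution, and the generator does not know the correlations.

\begin{theorem}\label{thm:kappa}
For all $n,S$, $\kappa\ge1$ and $0<\eps<1/2$, there is an explicit PRG with seed length $O(\kappa\log^3(\kappa nS/\eps))$ that $\eps$-fools $\kappa$-conditioned programs of size $S$ on $\R^n$.
\end{theorem}

Theorem~\ref{thm:main} is the case $\kappa=1$. A symmetric function of $m\le n$ halfspaces is computed by a counter with $O(m^2)$ edges, which gives the following.

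\begin{corollary}\label{cor:sym}
There is an explicit PRG with seed length $O(\kappa\log^3(\kappa n/\eps))$ that $\eps$-fools every symmetric function of halfspaces in $\R^n$ whose normals have a Gram matrix with condition number at most $\kappa$.
\end{corollary}

This answers the question of~\cite{QYZZ26} for Gaussian inputs and polylogarithmic $\kappa$. It does not address arbitrary normals or Boolean inputs.

If the measurements are noisy, the forms need not be linearly independent.

\begin{corollary}\label{cor:noisy}
Let $R,\nu>0$ and $\kappa=1+R/\nu^2$, and let $Y$ be the output of the generator in Theorem~\ref{thm:kappa}. For every $A\in\R^{m\times n}$ with $AA^\top\preceq RI$ and every orthogonal program $F$ of size $S$ on $\R^m$,
\[
 |\E F(AY+\xi)-\E F(Ag+\xi)|\le\eps,
\]
where $\xi\sim N(0,\nu^2I)$ is independent of $Y$ and $g$.
\end{corollary}

For example, a program may make $R$ passes over its input, in $R$ different orthonormal bases, with noise of constant variance on each answer. The seed length is then nearly linear in $R$.

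A polynomial dependence on $\kappa$ is hard to avoid. We show in Proposition~\ref{prop:barrier} that replacing the factor $\kappa$ by $\kappa^{o(1)}$ would give seed length $S^{o(1)}$ for \emph{unrestricted} Boolean branching programs of size $S$. The generator of~\cite{IMZ12} for that class has seed length $S^{1/2+o(1)}$.

\section{Preliminaries}\label{sec:prelim}

Throughout, $g$ is a standard Gaussian vector of the appropriate dimension, independent of the other variables in the expression. We write $|x|$ for the Euclidean norm and $\|p\|=(\E p(g)^2)^{1/2}$. A generator is \emph{explicit} if it is computable in time polynomial in $n$ and its seed length. Outputs are rational vectors, followed by normalization in the case of the sphere.

\begin{definition}
A \emph{linear branching program} on $\R^n$ is a finite directed acyclic multigraph with one source, at least one edge, and sinks labeled $0$ or $1$. Each non-sink vertex $v$ carries a unit vector $u_v\in\R^n$. The edges $e$ leaving $v$ carry intervals $I_e$ that partition $\R$. On input $x$, the computation starts at the source and leaves $v$ along the edge with $\ip{u_v}{x}\in I_e$. It outputs the label of the sink that it reaches. The \emph{size} is the number of edges. The program is \emph{orthogonal} if the vectors on each directed path are pairwise orthogonal.
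\end{definition}

Some restriction like the one to intervals is necessary. Otherwise one query could recognize the finite support of any generator.

For an edge $e=(v,v')$, define
\[
 a_v(x)=\one[\text{the computation visits }v],\qquad
 \phi_e(x)=\one[\ip{u_v}{x}\in I_e],
\]
and let $b_{v'}(x)$ be the output of the computation started at $v'$. Let $\Pre(v)$ be the span of the vectors at proper ancestors of $v$. Let $\Post(v')$ be the span of the vectors at $v'$ and its descendants. Then $a_v$, $\phi_e$ and $b_{v'}$ depend only on the projections of $x$ to $\Pre(v)$, $\R u_v$ and $\Post(v')$, respectively. In an orthogonal program these three subspaces are pairwise orthogonal, because an ancestor of $v$, the edge $e$ and a descendant of $v'$ always lie on a common path.

We will often use that orthogonal programs of size $S$ are closed under substitutions $x\mapsto a+sx$ with $a\in\R^n$ and $s>0$, since these only change the intervals. The same holds for $\kappa$-conditioned programs.

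\subsection{Hermite Analysis}

The facts in this subsection are standard; see~\cite{Jan97,OD14}. All functions below are measurable and grow at most polynomially.

Let $h_0=1,h_1,h_2,\dots$ be the orthonormal Hermite polynomials. Let $P_j$ be the orthogonal projection onto the span of the products $\prod_ih_{\alpha_i}(x_i)$ with $\sum_i\alpha_i=j$. This space does not depend on the orthonormal coordinates used to define it. We regard $P_jp$ as a polynomial, and we define
\[
 p^{\ge k}=p-\sum_{j<k}P_jp
\]
pointwise. For $0<\rho<1$, the noise operator is
\[
 T_\rho p(z)=\E\,p\big(\rho z+\sqrt{1-\rho^2}\,g\big),
\]
and it satisfies $T_\rho P_jp=\rho^jP_jp$. If $p$ depends only on the projection to a subspace, then so does $P_jp$. If $p$ and $q$ depend on orthogonal subspaces, then
\begin{equation}\label{eq:product}
 P_j(pq)=\sum_{i=0}^jP_ip\cdot P_{j-i}q,\qquad T_\rho(pq)=T_\rho p\cdot T_\rho q .
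\end{equation}

In one dimension we need two consequences of Mehler's formula. For bounded $\phi:\R\to\R$ with Hermite coefficients $\widehat\phi(j)$, every $s\in\R$, and $0<t<1$,
\begin{equation}\label{eq:mehler}
 T_\rho\phi(s)=\sum_{j\ge0}\rho^j\widehat\phi(j)h_j(s),\qquad
 \sum_{j\ge0}t^jh_j(s)^2=\frac{1}{\sqrt{1-t^2}}\exp\Big(\frac{ts^2}{1+t}\Big).
\end{equation}

\subsection{Pseudorandom Primitives}

\begin{definition}
A random vector $Z\in\R^n$ is a \emph{$d$-design} if $\E p(Z)=\E p(g)$ for every polynomial $p$ of degree at most $d$.
\end{definition}

A vector of $d$-wise independent standard Gaussians is a $d$-design. As in~\cite{Kan11}, we use a discrete vector that is coupled to an exact design.

\begin{lemma}\label{lem:design}
Let $b\ge2$ be an integer with $4^b\ge n$, and put $\beta=2^{-b}$. There is a random vector $\widetilde Z\in\R^n$, determined by $4kb$ random bits, and a coupling with a $2k$-design $Z$, such that
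\[
 \Pr\big[\max_j|\widetilde Z_j-Z_j|>\beta\big]\le2n\beta .
\]
Each coordinate of $\widetilde Z$ can be computed to $c$ bits in time $\poly(k,b,c)$.
\end{lemma}

\begin{proof}
Evaluate a random polynomial of degree less than $2k$ over $\F_{4^b}$ at $n$ distinct points. This uses $4kb$ bits and gives $2k$-wise independent uniform values $V_1,\dots,V_n\in\{0,\dots,4^b-1\}$. Let $\Phi$ be the Gaussian distribution function and $Q=\Phi^{-1}$. Let $\Theta_1,\dots,\Theta_n$ be independent and uniform in $(0,1)$, and set
\[
 \widetilde Z_j=Q\big(\beta^2(V_j+\tfrac12)\big),\qquad Z_j=Q\big(\beta^2(V_j+\Theta_j)\big).
\]
The $Z_j$ are $2k$-wise independent standard Gaussians, and $\widetilde Z_j$ can be computed by binary search.

With probability $1-2\beta$, the interval $[\beta^2V_j,\beta^2(V_j+1)]$ lies in $[\beta,1-\beta]$. On this range $Q'\le2/\beta$, by the standard inequality $\Phi'(s)\ge\frac12(1-\Phi(|s|))$. In that case $|\widetilde Z_j-Z_j|\le\beta$. A union bound over $j$ finishes the proof.
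\end{proof}

\section{The Generator}\label{sec:generator}

We first describe an idealized distribution, which has the form used in~\cite{Kan14}. Set
\[
 \tau=\frac{1}{6\sqrt\kappa},\qquad\sigma=\sqrt{1-\tau^2}.
\]
For independent $2k$-designs $Z_1,\dots,Z_r$, let
\begin{equation}\label{eq:W}
 W=\sum_{i=1}^r\tau\sigma^{i-1}Z_i+\sigma^rg .
\end{equation}

\begin{lemma}\label{lem:ideal}
Every $\kappa$-conditioned program $f$ of size $S$ satisfies
\[
 |\E f(W)-\E f(g)|\le4rS\,2^{-k}.
\]
\end{lemma}

The actual generator omits the last term of~\eqref{eq:W} and rounds the others. The next lemma shows that this is harmless.

\begin{lemma}\label{lem:robust}
Suppose that $Y$ is coupled with $W$ so that $\Pr[|Y-W|>\delta]\le\eta$. Then every $\kappa$-conditioned program $f$ of size $S$ satisfies
\[
 |\E f(Y)-\E f(g)|\le16rS\,2^{-k}+S\delta+\eta .
\]
\end{lemma}

Neither bound involves the dimension. We now deduce the theorems.

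\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:kappa}]
Choose
\begin{itemize}
\item $\delta=\eps/(4S)$,
\item $r=\lceil36\kappa\ln(32n/(\eps\delta^2))\rceil$,
\item $k=\lceil\log_2(64rS/\eps)\rceil$,
\item $b=\lceil\log_2(4rn/\delta)\rceil$ and $\beta=2^{-b}$.
\end{itemize}
Take independent copies $(\widetilde Z_i,Z_i)$, for $1\le i\le r$, of the pair in Lemma~\ref{lem:design}. The generator outputs a rational vector $Y$ that is within $\beta$, in each coordinate, of
\[
 \sum_{i=1}^r\tau\sigma^{i-1}\widetilde Z_i .
\]
Its seed length is $4rkb=O(\kappa\log^3(\kappa nS/\eps))$.

Except with probability $2rn\beta\le\eps/8$, every coordinate of every $\widetilde Z_i-Z_i$ has absolute value at most $\beta$. In that case
\[
 \Big|Y-\sum_i\tau\sigma^{i-1}Z_i\Big|\le\sqrt n\,(r+1)\beta\le\delta/2 .
\]
Also $\sigma^{2r}\le\exp(-r/(36\kappa))\le\eps\delta^2/(32n)$. By Markov's inequality,
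\[
 \Pr[\sigma^r|g|>\delta/2]\le4n\sigma^{2r}/\delta^2\le\eps/8 .
\]
So Lemma~\ref{lem:robust} applies with $\eta=\eps/4$, and each of its three error terms is at most $\eps/4$.
\end{proof}

\section{Proof Strategy}\label{sec:strategy}

A hybrid argument reduces Lemma~\ref{lem:ideal} to a single round. For an orthogonal program $f$ and a $2k$-design $Z$, we must compare $\E T_\rho f(Z)$ with $\E f(g)$. The part of $f$ of degree below $k$ has the correct expectation, so the error is exactly
\[
 \E\,T_\rho f^{\ge k}(Z).
\]
For Gaussian $Z$, Parseval's identity shows that $T_\rho f^{\ge k}(Z)$ is small, whatever the bounded function $f$. But a design may be supported on the rare points where this tail is large. We therefore need a pointwise bound on the tail in terms of polynomials of degree at most $2k$.

To obtain one, we follow a path of the program and add up the Hermite degrees contributed by its queries. We stop at the edge $e=(v,v')$ on which the total reaches or passes $k$. This writes $f^{\ge k}$ as a sum of only $kS$ terms of the form
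\[
 \underbrace{P_ja_v}_{\text{polynomial}}\ \cdot\
 \underbrace{\phi_e^{\ge k-j}}_{\text{one-dimensional tail}}\ \cdot\
 \underbrace{b_{v'}}_{\text{bounded}} .
\]
The three factors depend on orthogonal subspaces, so noise acts on them separately. It multiplies the first by $\rho^j$ and keeps the third in $[0,1]$. The square of the second becomes dominated by a polynomial of mean $O(\rho)^{2(k-j)}$. Cauchy--Schwarz then bounds the whole term by $O(\rho)^k$, using only moments of degree at most $2k$.

For a $\kappa$-conditioned program the answers are correlated, and this factorization fails. We restore it by splitting the noise in the answers into three independent parts. The first completes the pseudorandom signal to a design with identity covariance. The second serves as the independent noise in the argument above. The third is fixed and absorbed into the thresholds.

\section{Proof of Lemma~\ref{lem:ideal}}

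We begin with the decomposition. It is the Hermite counterpart of the one in~\cite{FK18}, indexed by edges to allow adaptivity as in~\cite{CLTW23}.

\begin{proposition}\label{prop:decomp}
For every orthogonal program $f$ and every $k\ge1$, the following identity holds pointwise:
\[
 f^{\ge k}=\sum_{e=(v,v')}\ \sum_{j=0}^{k-1}P_ja_v\cdot\phi_e^{\ge k-j}\cdot b_{v'} .
\]
\end{proposition}

\begin{proof}
Suppose that $p$ and $q$ depend on orthogonal subspaces. By~\eqref{eq:product}, the part of $pq$ of degree below $k$ is $\sum_{j<k}P_jp\cdot(q-q^{\ge k-j})$. Subtracting this from $pq$ gives
\[
 (pq)^{\ge k}=p^{\ge k}\,q+\sum_{j<k}P_jp\cdot q^{\ge k-j}.
\]
Let $e_1,\dots,e_L$ be a path from the source to an accepting sink. Its queries are orthogonal, and the constant function satisfies $1^{\ge k}=0$. Induction on $L$ therefore gives
\[
 (\phi_{e_1}\cdots\phi_{e_L})^{\ge k}
 =\sum_{t=1}^L\sum_{j<k}P_j(\phi_{e_1}\cdots\phi_{e_{t-1}})\cdot\phi_{e_t}^{\ge k-j}\cdot\phi_{e_{t+1}}\cdots\phi_{e_L}.
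\]
Sum this over all accepting paths. The left side becomes $f^{\ge k}$. On the right, collect the terms in which $e_t$ is a given edge $e=(v,v')$. The prefix then ranges over all paths from the source to $v$, and the suffix ranges independently over all paths from $v'$ to an accepting sink. The indicators of these paths sum to $a_v$ and $b_{v'}$, respectively. The claim follows from linearity of $P_j$.
\end{proof}

Next we bound the tail of a single query.

\begin{lemma}\label{lem:tail}
Let $\phi:\R\to[0,1]$ be measurable, let $d\ge1$ be an integer, and let $0<\rho<1$. For every $s\in\R$,
\[
 \big(T_\rho\phi^{\ge d}(s)\big)^2\le q_d(s):=5(\mathrm e\rho^2)^d\Big(2+\frac{s^2}{d}\Big)^d .
\]
The polynomial $q_d$ has degree $2d$ and satisfies $\E q_d(g)\le5(3\rho)^{2d}$.
\end{lemma}

\begin{proof}
Fix $s$, and put
\[
 t=\frac{d}{2d+s^2},\qquad\lambda=\frac{\rho}{\sqrt t},\qquad M=\Big(\sum_{j\ge0}t^jh_j(s)^2\Big)^{1/2}.
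\]
Since $t\le1/2$ and $ts^2\le d$, formula~\eqref{eq:mehler} gives $1\le M^2\le\sqrt{4/3}\,\mathrm e^d$. Write $c_j=\widehat\phi(j)\,t^{j/2}h_j(s)$. By Cauchy--Schwarz and Parseval, $\sum_j|c_j|\le\|\phi\|M\le M$. Using~\eqref{eq:mehler} again,
\[
 T_\rho\phi^{\ge d}(s)=\sum_{j\ge d}\lambda^jc_j=T_\rho\phi(s)-\sum_{j<d}\lambda^jc_j .
\]
If $\lambda\le1$, the first expression has absolute value at most $\lambda^dM$. If $\lambda>1$, the second has absolute value at most $1+\lambda^dM\le2\lambda^dM$. In both cases the square is at most
\[
 4\lambda^{2d}M^2\le5\,\mathrm e^d\rho^{2d}t^{-d}=q_d(s).
\]
For the mean, note that $\E g^{2i}=1\cdot3\cdots(2i-1)\le i^i\le d^i$ for $1\le i\le d$. Hence
\[
 \E\Big(2+\frac{g^2}{d}\Big)^d\le\sum_{i=0}^d\binom di2^{d-i}=3^d ,
\]
and the bound follows because $3\mathrm e<9$.
\end{proof}

These two statements show that a design plus noise fools orthogonal programs.

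\begin{lemma}\label{lem:step}
Let $f$ be an orthogonal program of size $S$, let $Z$ be a $2k$-design, and let $0<\rho<1$. Then
\[
 \Big|\E f\big(\rho Z+\sqrt{1-\rho^2}\,g\big)-\E f(g)\Big|\le4S(3\rho)^k .
\]
\end{lemma}

\begin{proof}
We have $T_\rho f=\sum_{j<k}\rho^jP_jf+T_\rho f^{\ge k}$. The sum is a polynomial of degree below $k$, so its expectation under $Z$ is $P_0f=\E f(g)$. It remains to bound $\E|T_\rho f^{\ge k}(Z)|$.

Consider the term of Proposition~\ref{prop:decomp} indexed by $e=(v,v')$ and $j$. Its factors depend on the pairwise orthogonal subspaces $\Pre(v)$, $\R u_v$ and $\Post(v')$. By~\eqref{eq:product}, applying $T_\rho$ to it gives
\[
 \rho^jP_ja_v(z)\cdot T_\rho\one_{I_e}^{\ge k-j}\big(\ip{u_v}{z}\big)\cdot T_\rho b_{v'}(z).
\]
The last factor lies in $[0,1]$. By Cauchy--Schwarz and Lemma~\ref{lem:tail}, the expected absolute value of this product at $z=Z$ is at most
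\[
 \rho^j\big(\E\,(P_ja_v(Z))^2\big)^{1/2}\big(\E\,q_{k-j}(\ip{u_v}{Z})\big)^{1/2}.
\]
Both expectations are of polynomials of degree at most $2k$, so we may replace $Z$ by $g$. Since $\|P_ja_v\|\le\|a_v\|\le1$ and $u_v$ is a unit vector, the result is at most
\[
 \rho^j\cdot\sqrt5\,(3\rho)^{k-j}=\sqrt5\,(3\rho)^k3^{-j}.
\]
Summing over $j$ and the $S$ edges gives at most $\frac32\sqrt5\,S(3\rho)^k\le4S(3\rho)^k$.
\end{proof}

We now pass to correlated queries. Recall that $\tau=1/(6\sqrt\kappa)$ and $\sigma^2=1-\tau^2$.

\begin{lemma}\label{lem:kstep}
Let $f$ be a $\kappa$-conditioned program of size $S$, and let $Z$ be a $2k$-design. Then
\[
 |\E f(\tau Z+\sigma g)-\E f(g)|\le4S\,2^{-k}.
\]
\end{lemma}

\begin{proof}
Write $f(x)=F(Ax)$ with $A\in\R^{m\times n}$, and put $\Gamma=AA^\top$ and $\rho=1/6$. Since $I\preceq\Gamma\preceq\kappa I$, we can take Gaussian vectors in $\R^m$,
\[
 C\sim N(0,I-\Gamma/\kappa),\qquad g'\sim N(0,I),\qquad H\sim N(0,\Gamma-I),
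\]
independent of each other and of $Z$. Set $Z'=AZ/\sqrt\kappa+C$.

We claim that $Z'$ is a $2k$-design. If $p$ has degree at most $2k$, then so does the polynomial $z\mapsto\E_C\,p(Az/\sqrt\kappa+C)$. Thus $\E p(Z')$ is unchanged when $Z$ is replaced by a standard Gaussian. After that replacement, $Z'$ is a centered Gaussian with covariance $I$, which proves the claim.

The vector $\rho Z'+\sqrt{1-\rho^2}\,g'+H$ equals $\tau AZ$ plus an independent centered Gaussian with covariance
\[
 \rho^2(I-\Gamma/\kappa)+(1-\rho^2)I+(\Gamma-I)=\sigma^2\Gamma .
\]
It therefore has the same law as $A(\tau Z+\sigma g)$. Similarly, $g'+H$ has the same law as $Ag$. For each fixed $H$, the function $y\mapsto F(H+y)$ is an orthogonal program of size $S$. Apply Lemma~\ref{lem:step} to this program and to $Z'$, and average over $H$.
\end{proof}

\subsection{Completing the Proof of Lemma~\ref{lem:ideal}}

\begin{proof}
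For $0\le i\le r$, let $W_i=\sum_{j\le i}\tau\sigma^{j-1}Z_j+\sigma^ig$. Then $W_0=g$ and $W_r=W$. Fix $i\ge1$, condition on $Z_1,\dots,Z_{i-1}$, and define
\[
 f'(x)=f\Big(\sum_{j<i}\tau\sigma^{j-1}Z_j+\sigma^{i-1}x\Big).
\]
This is a $\kappa$-conditioned program of size $S$. Moreover $f(W_{i-1})=f'(g)$ and $f(W_i)=f'(\tau Z_i+\sigma g)$. By Lemma~\ref{lem:kstep}, their expectations differ by at most $4S2^{-k}$. Summing over $i$ proves the lemma.
\end{proof}

\section{Proof of Lemma~\ref{lem:robust}}

A small perturbation changes the output only if the input is close to one of the hyperplanes of the program. Closeness to a hyperplane is itself tested by a small program, so Lemma~\ref{lem:ideal} bounds its probability.

\begin{proof}
Write $f(x)=F(Ax)$. For a non-sink vertex $v$ of $F$, put $w_v=A^\top u_v$, which is nonzero because $AA^\top\succeq I$. There are at most $S$ pairs $(v,\theta)$ in which $\theta$ is a finite endpoint of an interval at $v$. To each pair we associate the slab
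\[
 \big\{x:\ |\ip{w_v}{x}-\theta|\le\delta|w_v|\big\}.
\]
Its Gaussian measure is at most $2\delta/\sqrt{2\pi}\le\delta$. Its indicator is an orthogonal program of size $3$. By Lemma~\ref{lem:ideal}, it contains $W$ with probability at most $\delta+12r2^{-k}$.

Suppose that $|Y-W|\le\delta$ and $f(Y)\ne f(W)$. Let $v$ be the first vertex at which the two computations take different edges. Some endpoint $\theta$ at $v$ lies in the closed interval between $\ip{w_v}{Y}$ and $\ip{w_v}{W}$. So $W$ lies in the slab of $(v,\theta)$. It follows that
\[
 \Pr[f(Y)\ne f(W)]\le\eta+S(\delta+12r2^{-k}).
\]
Adding the error from Lemma~\ref{lem:ideal} for $f$ itself gives the stated bound.
\end{proof}

\section{Proofs of the Corollaries}

We use the usual sandwiching principle. If $f^-\le f\le f^+$ pointwise, $\E(f^+-f^-)(g)\le\eta$, and a generator $\eps'$-fools both $f^-$ and $f^+$, then it $(\eps'+\eta)$-fools $f$.

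\subsection{The Sphere}

We first show that an orthogonal program can keep track of the norm of its input.

\begin{lemma}\label{lem:window}
Let $n\ge2$, let $p$ be an orthogonal program of size $S$, let $M\ge1$ and $0<\eta<1$, and let $J\subseteq[0,M]$ be an interval. There are orthogonal programs $p^-$ and $p^+$ of size $\poly(n,S,M,1/\eta)$ such that
\[
 p^-(x)\le p(x)\,\one[|x|^2\in J]\le p^+(x)\quad\text{for all }x,
 \qquad\E(p^+-p^-)(g)\le2\eta .
\]
\end{lemma}

\begin{proof}
We first make the program full, as in~\cite{GPT22}. Let $V_v=\Pre(v)$ for non-sinks and $V_v=\R^n$ for sinks. For every edge $(v,v')$ we have $V_v\oplus\R u_v\subseteq V_{v'}$. Subdivide the edge by dummy queries that read an orthonormal basis of the orthogonal complement of $V_v\oplus\R u_v$ in $V_{v'}$. By induction, every path from the source to $v$ now reads an orthonormal basis of $V_v$. In particular, the squared answers along a complete computation sum to $|x|^2$.

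Add a counter that sums the squared answers, each rounded down to a multiple of $\eta/n$. Reject if the counter exceeds $M$, in which case $|x|^2\notin J$. The counter has $O(nM/\eta)$ values, and each query needs $O(nM/\eta)$ additional endpoints. If it ends with value $N$, then $|x|^2\in[N,N+\eta]$.

Let $p^-$ accept when $p$ accepts and $[N,N+\eta]\subseteq J$. Let $p^+$ accept when $p$ accepts and $[N,N+\eta]$ meets $J$. They differ only if $|x|^2$ is within $\eta$ of an endpoint of $J$. The density of $|g|^2$ is at most $1/2$, so this has probability at most $2\eta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sphere}]
We output $Y/|Y|$, where $Y$ comes from Theorem~\ref{thm:main} with parameters chosen below. If $Y=0$, we output any fixed unit vector.

Let $f$ be an orthogonal program of size $S$. Put $a=\eps/8$, $M=16n/\eps$ and $\delta=\eps/(32S\sqrt n)$. Divide $[a,M)$ into $K=\poly(nS/\eps)$ intervals $J_i=[\lambda_i^2,\lambda_{i+1}^2)$ of length at most $a\delta$. Write $\chi_i(x)=\one[|x|^2\in J_i]$, and define
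\[
 \widetilde f(x)=\sum_i\chi_i(x)f(x/\lambda_i).
\]
If $\chi_i(x)=1$, then $x/\lambda_i$ and $x/|x|$ are at distance $|x|/\lambda_i-1\le\delta$. As in the proof of Lemma~\ref{lem:robust}, it follows that $|f(x/|x|)-\widetilde f(x)|\le D(x)$, where
\[
 D(x)=1-\sum_i\chi_i(x)+\sum_{(v,\theta)}\sum_i\chi_i(x)\,\one\big[|\ip{u_v}{x/\lambda_i}-\theta|\le\delta\big].
\]
Here $(v,\theta)$ ranges over the at most $S$ vertex--endpoint pairs of $f$.

We have $\Pr[|g|^2\notin[a,M)]\le a/2+n/M=\eps/8$. For each $(v,\theta)$, the inner sum is at most the indicator that $\ip{u_v}{x/|x|}$ is within $2\delta$ of $\theta$. For $n\ge3$, a coordinate of a uniform unit vector has density at most $\sqrt n$. Hence $\E D(g)\le\eps/8+4S\delta\sqrt n=\eps/4$.

Apart from the constant term, $\widetilde f$ and $D$ together consist of at most $K(S+2)$ signed terms of the form in Lemma~\ref{lem:window}. By that lemma and Theorem~\ref{thm:main}, we can fool each term with error $\alpha=\eps/(2K(S+2))$ using seed length $O(\log^3(nS/\eps))$. Then
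\[
 \big|\E f(Y/|Y|)-\E f(g/|g|)\big|\le2\,\E D(g)+K(S+2)\alpha\le\eps .\qedhere
\]
\end{proof}

\subsection{Additive Tests}

We use the monotone rounding argument of Meka and Zuckerman~\cite{MZ13}.

\begin{proof}[Proof of Corollary~\ref{cor:additive}]
Let $f$ be the test and let $\eta=1/\lceil4(n+1)/\eps\rceil$. For $0\le i\le n$, put $R_i=\sum_{j>i}\psi_j(\ip{u_j}{g})$. Call a downward closed subset of $\R$ a \emph{ray}. Let $\mathcal H_i$ consist of $\emptyset$, $\R$, and the open and closed rays ending at the $\eta,2\eta,\dots,(1-\eta)$ quantiles of $R_i$. For a ray $H$, let $H^-\subseteq H\subseteq H^+$ be its nearest neighbors in $\mathcal H_i$. Then $\Pr[R_i\in H^+\setminus H^-]\le\eta$.

The program $f^+$ reads $u_1,\dots,u_n$ in order. After $i$ queries it stores a ray $H_i\in\mathcal H_i$, given by
\[
 H_0=(-\infty,\theta]^+,\qquad H_i=\big(H_{i-1}-\psi_i(\ip{u_i}{x})\big)^+ .
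\]
It accepts if $0\in H_n$. Rounding only enlarges the rays, so $f^+\ge f$. On Gaussian input, $R_i$ is independent of the first $i$ answers. Thus each of the $n+1$ roundings increases the acceptance probability by at most $\eta$, and $\E f^+(g)\le\E f(g)+\eps/4$. Rounding downward gives $f^-\le f$ with $\E f^-(g)\ge\E f(g)-\eps/4$.

Each transition is monotone on each piece of $\psi_i$, so it needs $O(B/\eta)$ intervals. Hence $f^-$ and $f^+$ are orthogonal programs of size $O(nB/\eta^2)$. Apply Theorem~\ref{thm:main} with error $\eps/2$.
\end{proof}

\subsection{Noisy Measurements}

\begin{proof}[Proof of Corollary~\ref{cor:noisy}]
The matrix $A'=[\,A/\nu\mid I\,]$ satisfies $I\preceq A'A'^\top\preceq\kappa I$. So
\[
 f(x,x')=F(Ax+\nu x')=F\big(\nu A'(x,x')\big)
\]
is a $\kappa$-conditioned program of size $S$ on $\R^{n+m}$.

In~\eqref{eq:W}, append $m$ fresh independent standard Gaussian coordinates to each $Z_i$ and to $g$. The extended $Z_i$ are still independent $2k$-designs. The extended sum is $(W,W')$, where $W'$ is a standard Gaussian vector independent of $(Y,W)$, because $\sum_{i\le r}\tau^2\sigma^{2(i-1)}+\sigma^{2r}=1$. The distance between $(Y,W')$ and $(W,W')$ is $|Y-W|$. Lemma~\ref{lem:robust} therefore applies to $(Y,W')$ with the parameters of Section~\ref{sec:generator}. Take $\xi=\nu W'$.
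\end{proof}

\subsection{The Dependence on the Condition Number}

\begin{proposition}\label{prop:barrier}
Suppose that $Y$ $\eps$-fools $(9S/\eps^2)$-conditioned programs of size $6S$ on $\R^{n+S}$, where $0<\eps<1$. Then the signs of the first $n$ coordinates of $Y$ fool every Boolean branching program with $S$ query vertices, with error at most $4S\eps$.
\end{proposition}

\begin{proof}
Suppose that vertex $t$ of the Boolean program reads bit $i(t)$. Replace that query by the sign of $x_{i(t)}+\eps x_{n+t}$. The Gram matrix of these $S$ forms is $N+\eps^2I$ with $0\preceq N\preceq SI$. Each form is read at only one vertex. So the new program is $(1+S/\eps^2)$-conditioned and has size $2S$.

The two programs agree unless, for some $t$, the forms $x_{i(t)}$ and $x_{i(t)}+\eps x_{n+t}$ have different signs. This event has Gaussian probability $\arctan(\eps)/\pi\le\eps$. The Gram matrix of these two forms has trace at most $3$ and determinant $\eps^2$. So the event is computed by a $(9/\eps^2)$-conditioned program of size $6$, and it has probability at most $2\eps$ under $Y$. The total error is at most $\eps+S\eps+2S\eps\le4S\eps$.
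\end{proof}

Taking $\eps=1/(40S)$ makes the condition number polynomial in $S$. For $n\le S$, a seed of length $\kappa^{o(1)}\poly(\log(nS/\eps))$ in Theorem~\ref{thm:kappa} would therefore fool unrestricted branching programs with constant error and seed length $S^{o(1)}$.

\end{document}
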